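# Infinitely generated higher homotopy groups of moduli spaces of Ricci positive metrics on homotopy spheres

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a closed manifold $\Sigma$, let $\mathcal M(\Sigma)$ be the quotient of the space of smooth Riemannian metrics by the full diffeomorphism group. Let $\mathcal M^{\mathrm{Ric}>0}(\Sigma)$ be the subspace given by metrics of positive Ricci curvature.

**Previous results.** Wraith [W] proved that $\mathcal M^{\mathrm{Ric}>0}(\Sigma)$ has infinitely many components if $\Sigma^{4k-1}$, $k>1$, is a homotopy sphere bounding a parallelisable manifold. The same conclusion is known for many other manifolds; see Kreck–Stolz [KS], Burdick [Bu], Dessai [D] and the references there.

Nontrivial higher homotopy or homology is known for several related spaces:

- the space of Ricci positive metrics before taking the quotient [CSS, BEW];
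- the *observer* moduli space of Ricci positive metrics on odd-dimensional spheres, where one divides only by diffeomorphisms fixing a tangent frame [BWW];
- the moduli space of positive scalar curvature metrics on certain non-spin manifolds [BHSW];
- the moduli space of nonnegative Ricci curvature metrics on products with tori [TW].

Whether $\mathcal M^{\mathrm{Ric}>0}$ itself can have nontrivial higher homotopy groups is raised as an open problem in [HSS] and [BWW]. Dessai [D, §2] recorded in November 2025 that the only known nontrivial information about this space, for any manifold, concerned its components. I know of no later result on this question.

**Theorem.** *Let $n\ge 29$, and let $\Sigma^n$ be a homotopy sphere bounding a parallelisable manifold. Then $\mathcal M^{\mathrm{Ric}>0}(\Sigma)$ has a path component $\mathcal C$ such that, for every odd $j\ge3$, the composite*
$$\pi_j(\mathcal C)\otimes\mathbb Q\longrightarrow H_j(\mathcal C;\mathbb Q)\longrightarrow H_j(\mathcal M(\Sigma);\mathbb Q)$$
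*has infinite-dimensional image. For the standard sphere, the component of the round metric has this property. If $n\equiv3 \pmod 4$, infinitely many components have this property.*

In dimensions $4k-1\ge31$ this strengthens Wraith's theorem: there are infinitely many components, each with homotopy and homology groups of infinite rank in every odd degree $j\ge 3$. The theorem also applies to standard spheres in all dimensions $n\geq 29$ and to Kervaire spheres. Since the classes survive in $\mathcal M(\Sigma)$, they survive in the moduli space of positive scalar curvature metrics. No claim is made for $n<29$ or for even $j$.

**Method.** Call a circle subgroup of $\mathrm{Diff}(\Sigma)$ *rigid* if it lies in no larger compact connected Lie subgroup, and no diffeomorphism conjugates it to itself by inversion. Each rigid circle defines classes in $H^{2i+1}(\mathcal M(\Sigma);\mathbb Q)$ for $i\ge 1$ (§5). We evaluate them on circle-equivariant families of Ricci positive metrics over $\mathbb C^{i+1}\cup\{\infty\}$, with the rigid action on the fibre over $0$. The metrics come from a construction that accepts arbitrary families of knots (§2). Components are distinguished in §3, and the rigid actions are built in §4.

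**Convention.** Parameters in metric constructions are chosen in order, each sufficiently small in terms of the earlier ones. The thresholds are uniform when the data and the earlier parameters range over compact sets. Any two such choices are therefore joined by a path of such choices: shrink the later parameters first.

## 2. Ricci positive metrics from knots

A metric on an $\mathrm{Sp}(1)$-manifold *has round orbits* if it is invariant and the action fields satisfy $|\xi^*|=f|\xi|$ for all $\xi\in\operatorname{Im}\mathbb H$, with $f$ an invariant function. This condition is preserved by convex combinations and by invariant conformal changes.

### 2.1 The local model

Let $\mu:\mathbb H^2\to\mathbb R\oplus\mathbb H=\mathbb R^5$ be the Hopf map $\mu(v)=(|v_1|^2-|v_2|^2,\,2v_1\bar v_2)$. It is invariant under right multiplication by $\mathrm{Sp}(1)$ and equivariant for $\mathrm{Sp}(2)\to \mathrm{SO}(5)$. Put $x=\mu(v)$, $r=|x|=|v|^2$, and $\theta=r^{-1}\operatorname{Im}(\bar v_1dv_1+\bar v_2dv_2)$. For $\epsilon>0$ define
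$$b_\epsilon=\frac{\epsilon}{r}|dx|^2+\frac{4\epsilon^2r}{r+\epsilon}|\theta|^2=4\epsilon|dv|^2-\frac{4\epsilon}{r+\epsilon}|r\theta|^2,\qquad \tau_\epsilon=|dx|^2+b_\epsilon .$$
Both are smooth metrics on $\mathbb H^2$ with round orbits. The metric $\tau_\epsilon$ is a quaternionic analogue of the Taub–NUT metric.

**Lemma 1.** *Put $q=\epsilon/(r+\epsilon)^3$. The metric $\tau_\epsilon$ has $\mathrm{Ric}\ge q$, and planes containing the radial direction have curvature at most $q$. Moreover*
$$|dr|\le1,\qquad 0<\nabla^2r\le\frac1{r+\epsilon},\qquad \Delta r=\frac4{r+\epsilon}.$$

*Proof.* By scaling take $\epsilon=1$. Then $\tau_1=dt^2+h^2g_{S^4}+f^2|\theta|^2$, where
$$r'=\sqrt{\tfrac r{1+r}},\qquad h=\sqrt{r(1+r)},\qquad f=2\sqrt{\tfrac r{1+r}},$$
and primes denote $t$-derivatives. Thus $h'=\frac{1+2r}{2(1+r)}$, $f'=(1+r)^{-2}$, $h''/h=q/2$ and $f''/f=-q$. This gives the claim about radial planes.

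By symmetry the Ricci tensor is diagonal. Its radial, horizontal and vertical eigenvalues are
$$-4\frac{h''}h-3\frac{f''}f=q,\qquad 
-\frac{h''}h+3\Big(\frac{1-h'^2}{h^2}-\frac{f'h'}{fh}-\frac{f^2}{8h^4}\Big)=q,$$
$$-\frac{f''}f+2\frac{1-f'^2}{f^2}-4\frac{f'h'}{fh}+\frac{f^2}{4h^4}=\big(1+3r+2r^2+\tfrac12r^3\big)q .$$
The eigenvalues of $\nabla^2r$ are $r''=r'f'/f=\frac1{2(1+r)^2}$ and $r'h'/h=\frac{1+2r}{2(1+r)^2}$, each with multiplicity four. ∎

For $m\ge2$, let $g_Q$ be the metric induced on the sphere
$$Q=\{|y|^2+r^2=1\}\subset(\mathbb R^{m+1}\times\mathbb H^2,\ |dy|^2+\tau_\epsilon).$$
Identify $Q$ with the unit sphere by radial projection of $(y,2\sqrt\epsilon\, v)$.

**Lemma 2.**

*(a) The metric $g_Q$ is joined to the round metric by a smooth path of Ricci positive, $\mathrm O(m+1)\times\mathrm{Sp}(2)$-invariant metrics with round orbits.*

*(b) On $Q\cap\{r\le\frac12\}$ we have $\nabla_Q^2r\ge-4$ and $\Delta_Qr\ge\frac3{r+\epsilon}-4\dim Q$.*

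*Proof.* (a) Consider the level sets $\{F=c\}$, $c>0$, of $F=|y|^2+\alpha r^2+\beta r$, where $\alpha,\beta\ge0$ are not both zero. Let $\nu$ be the outward normal. The form $\mathrm{II}=\nabla^2F/|dF|$ is nonnegative, and is positive definite where $r>0$. The Gauss equation expresses the Ricci tensor of the level set as
$$\big[\mathrm{Ric}-R(\cdot,\nu,\nu,\cdot)\big]+\big[(\operatorname{tr}\mathrm{II})\,\mathrm{II}-\mathrm{II}^2\big].$$
Both brackets are nonnegative, the first by Lemma 1. The second is positive where $r>0$. Where $r=0$, the first is positive on $\mathbb H^2$ and the second on $TS^m$. So all these level sets are Ricci positive.

Move $(\alpha,\beta)$ from $(1,0)$ to $(0,4\epsilon)$ with $c=1$. Then let $c\to0$, dividing the metric by $c$. Since $\tau_\epsilon=4\epsilon|dv|^2$ at the origin, the limit is round, and the path is smooth in $\sqrt c$.

(b) For $F=|y|^2+r^2$, Lemma 1 gives $0\le\nabla^2F\le4$, and $|dF|\ge1$ in this region. Now use $\nabla_Q^2r=\nabla^2r|_{TQ}-\nu(r)\,\mathrm{II}$. ∎

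### 2.2 Knots

Let $n=m+8$. Let $(B,g)$ be the round unit sphere in $\mathbb R^{m+1}\times\mathbb R^5$, with coordinates $(y,x)$ and $y=(y_0,y')$. A *knot* is a smooth map $\phi:B\to\mathbb R^5$ that has $0$ as a regular value and equals $x$ near the hemisphere $\{y_0\le0\}$. Two knots are *isotopic* if a smooth path of knots joins them. Families of knots are always assumed to equal $x$ on a common neighbourhood of this hemisphere. Put
$$K=\phi^{-1}(0),\qquad M_\phi=\{(b,v)\in B\times\mathbb H^2:\ \phi(b)=\mu(v)\}.$$
Then $M_\phi$ is a closed $n$-manifold with a semifree $\mathrm{Sp}(1)$-action whose fixed set is $K$. This is the classical passage from knots to semifree actions, as in the work of Montgomery–Yang and Levine. The trivial knot $x$ gives $M_x=Q$.

A smooth family of knots gives a fibre bundle, by Ehresmann's theorem. The group $\mathcal G=\mathrm O(m)\times\mathrm{Sp}(2)$ acts on $B$ and $\mathbb H^2$, and it acts on knots by conjugation.

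**Proposition 3.** *For any compact smooth family of knots, the manifolds $M_\phi$ carry Ricci positive metrics with round orbits. These depend smoothly on $\phi$ and are natural under $\mathcal G$. Near $\{y_0\le0\}$ they equal $(1+\eta r)^{-2}g_Q$, where $\eta$ and $\epsilon$ are small parameters common to the family.*

*Proof.* All estimates below are uniform over the family.

*Step 1: normalisation.* The symmetric matrix $S=d\phi\,d\phi^*+\phi\phi^{T}$ is positive definite near $K$. It is the identity on any open set where $\phi=x$. Replace $\phi$ by $(\chi S^{-1/2}+(1-\chi)I)\phi$, where $\chi=\chi(|\phi|)$ is a cutoff with small support, equal to $1$ near $K$. Linear interpolation is a natural isotopy from the old knot to the new one. So we may assume that $d\phi$ is an isometry on the normal spaces of $K$.

Write $r=|\phi|$. Nearest-point projection to $K$, together with $\phi$, identifies a neighbourhood of $K$ with the product of $K$ and a small $5$-disc. On it define
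$$g^0=(1-r^2)g_K+|d\phi|^2+\big(d\sqrt{1-r^2}\big)^2 .$$
The smooth tensor $g^0-g$ vanishes along $K$, and vanishes identically near $\{y_0\le0\}$.

*Step 2: the base.* Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For small $\delta$ put
$$g'=g+\chi_0\big(\delta\log(\delta/r)\big)\,(g^0-g).$$
Then $g'=g^0$ near $K$, and $g'=g$ for $r\ge\delta$. The first two $r$-derivatives of the cutoff are $O(\delta/r)$ and $O(\delta/r^2)$, while $g^0-g=O(r)$. Hence $g'$ is $C^0$-close to $g$ and is $C^1$-bounded independently of $\delta$. Also $|\mathrm{Ric}_{g'}|\le c\delta/r$ for $r\le\delta$. In this step, $c$ denotes constants independent of $\delta$ and $\eta$.

Off $K$, the $g'$-Hessian of $r$ is
$$\nabla^2r=\frac1r\Big(\sum_a d\phi_a^2-dr^2\Big)+\sum_a\frac{\phi_a}r\nabla^2\phi_a .$$
The tensor in parentheses is nonnegative and has trace $4+O(r)$. So $\nabla^2r\ge-c$ and $\Delta r\ge4/r-c$.

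Let $w=1+\eta r$, with $\eta$ so small that $w\le2$. For a metric $\gamma$ on $B\setminus K$ or on $M_\phi$, put
$$\mathcal P(\gamma)=\mathrm{Ric}_\gamma+(n-2)\frac{\nabla^2w}w+\Big(\frac{\Delta w}w-(n-1)\frac{|dw|^2}{w^2}\Big)\gamma. \tag{1}$$
In dimension $n$ this is the Ricci tensor of $w^{-2}\gamma$. Our estimates give
$$\mathcal P(g')\ge \mathrm{Ric}_{g'}+(2\eta/r-c\eta)g'.$$
Choose $\eta$ with $c\eta<1$, and then $\delta$ with $(c+1)\delta<2\eta$. Considering $r\ge\delta$ and $r\le\delta$ separately, we get $\mathcal P(g')>0$ on $B\setminus K$.

*Step 3: the total space.* On $M_\phi$ the function $r=|v|^2$ is smooth. Let $\gamma_\epsilon$ be the metric induced by $g'+b_\epsilon$. We claim that $w^{-2}\gamma_\epsilon$ is Ricci positive for small $\epsilon$.

Where $g'=g^0$, the metric $\gamma_\epsilon$ is the warped product
$$(1-r^2)g_K+\tau_\epsilon+\big(d\sqrt{1-r^2}\big)^2.$$
Replacing $K$ by the unit sphere $S^m$ gives $g_Q$. This replacement changes the Ricci tensor only through the intrinsic term $\mathrm{Ric}_K$, and does not change the eigenvalues of $\nabla^2r$. So Lemma 2 gives
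$$\mathcal P(\gamma_\epsilon)\ge\Big(\frac{3\eta}{2(r+\epsilon)}-c'\Big)\gamma_\epsilon$$
there, with $c'$ independent of $\epsilon$. Fix $r_1>0$ so small that $g'=g^0$ for $r\le r_1$, and that this bound is positive whenever $r,\epsilon\le r_1$.

Over the compact set $\{r\ge r_1\}$, the manifold $M_\phi$ is a principal $\mathrm{Sp}(1)$-bundle with fixed connection $\theta$, and $\gamma_\epsilon=\bar g_\epsilon+f_\epsilon^2|\theta|^2$. As $\epsilon\to0$, we have $\bar g_\epsilon\to g'$ and $f_\epsilon/\epsilon\to2$ smoothly. By O'Neill's formulas, in orthonormal frames the horizontal block of $\mathcal P(\gamma_\epsilon)$ tends to $\mathcal P(g')>0$. The mixed block tends to $0$, and the vertical block is $2f_\epsilon^{-2}+O(1)$. This proves the claim. The other assertions follow from the formulas. ∎

### 2.3 Gluing two hemispheres

The next lemma uses Perelman's gluing [P] and a slowly varying neck in the manner of Perelman and Colding–Naber [CN]. We give a proof because we need its symmetry properties.

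**Lemma 4.** *Let $N_\pm$ be compact Ricci positive $n$-manifolds with totally geodesic boundary $E$. Let $g_s$, $0\le s\le1$, be a smooth path of Ricci positive metrics on $E$ joining the two boundary metrics. Then $N_+\cup (E\times I)\cup N_-$ has a Ricci positive metric. The construction works in compact families, commutes with isometries, and preserves round orbits.*

*Proof.* Multiply each metric by $e^{2\lambda\beta}$. Here $\beta$ is a function of the distance to the boundary, supported in a thin collar, with boundary value $0$ and outward derivative $1$. For small $\lambda>0$ the metrics stay Ricci positive, and the principal curvatures of the boundaries become $\lambda$.

*The neck.* Put $L=\log t$, $w=t/L$ and $s(t)=\kappa(\log\log t-\log\log t_0)$. Consider $dt^2+w^2g_{s(t)}$ on the interval where $0\le s\le 1$. The slices have shape operator $(w'/w)I+\frac12s'g_s^{-1}\partial_sg_s$, and
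$$s'=\frac{\kappa}{tL},\qquad \frac{w''}w=-\frac{1-2/L}{t^2L}.$$
For unit vectors $Y$ tangent to $E$, the Riccati, Gauss and Codazzi equations give
$$\mathrm{Ric}(\partial_t,\partial_t)=\frac{(n-1)(1-2/L)+O(\kappa)}{t^2L},\qquad \mathrm{Ric}(Y,Y)\ge\frac{cL^2-O(1)}{t^2},\qquad \mathrm{Ric}(\partial_t,Y)=O(t^{-2}),$$
with $c>0$. This is positive definite when $\kappa$ and $1/t_0$ are small. The principal curvatures of the slices are $(1+o(1))/t$.

Scale the neck by $w(t_0)^{-2}$. Its initial principal curvatures become $(1+o(1))/\log t_0<\lambda$. Attach $N_+$ at this end and a rescaled $N_-$ at the other. Near each junction the metric has the form $dt^2+h_t$, with $h_t$ continuous and piecewise smooth, and with $J=h'_{0-}-h'_{0+}$ positive definite.

*Smoothing.* Convolve $h_t$ in $t$ with $\rho_\sigma(t)=\sigma^{-1}\rho(t/\sigma)$. Here $\rho$ is an even mollifier supported in $[-1,1]$ and nonincreasing on $[0,1]$. Put $\ell(t)=\int_{-\infty}^t\rho_\sigma$. The Ricci tensor is affine in $h''$ and quadratic in $h'$. So for $|t|\le\sigma$ the new Ricci tensor is
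$$(1-\ell)\mathrm{Ric}_{0-}+\ell\,\mathrm{Ric}_{0+}+\tfrac12\rho_\sigma\big(J+(\operatorname{tr}J)\,dt^2\big)+O\big(\ell(1-\ell)\big)+O(\sigma).$$
Since $\ell(1-\ell)\le\sigma\rho_\sigma$, this is positive for small $\sigma$. For $|t|\ge\sigma$ the new metric is $C^2$-close to the old one, and we return to the old one with a fixed cutoff.

Each operation used has the stated family and symmetry properties. ∎

Let $N_\phi=M_\phi\cap\{y_0\ge0\}$, with the metric of Proposition 3. Its boundary $E$ is identified with $S^{n-1}\subset\mathbb R^m\times\mathbb H^2=\mathbb R^n$. It is totally geodesic, since reflection in $y_0$ is an isometry near $E$. Its metric is $(1+\eta r)^{-2}g_Q$ in dimension $n-1$. We may assume this is Ricci positive, by Proposition 3 in that dimension.

Multiplying (1) by $w$ gives an expression concave in $w$. Hence:

> $(*)$ For a fixed metric $\gamma$, the positive functions $w$ with $\mathrm{Ric}(w^{-2}\gamma)>0$ form a convex set.

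By $(*)$ and Lemma 2(a), the metric on $E$ is joined to the round metric by a path $g_s$ of $\mathcal G$-invariant Ricci positive metrics with round orbits. Given $A\in\mathrm{SO}(n)$, follow $g_s$ and then the reverse of $A^*g_s$, reparametrised to be smooth. Lemma 4 produces a closed Ricci positive manifold
$$X(\phi_+,\phi_-,A)=N_{\phi_+}\cup(E\times I)\cup_AN_{\phi_-}.$$

The manifold $X(\phi,x,I)$ is $\mathrm{Sp}(1)$-equivariantly diffeomorphic to $M_\phi$ and has round orbits. Let $\mathcal C(\phi)\subset\mathcal M^{\mathrm{Ric}>0}(M_\phi)$ be its path component. By our convention this does not depend on the parameters. Since the constructions work in families and $\mathrm{SO}(n)$ is connected,
$$X(\phi_+,\phi_-,A)\in\mathcal C(\phi)\quad\text{if $\phi_+$ is isotopic to $\phi$ and $\phi_-$ is isotopic to $x$.}\tag{2}$$

The component $\mathcal C(x)$ contains the round metric. To see this, deform both copies of $N_x$ to round hemispheres by $(*)$ and Lemma 2(a). Their boundaries remain totally geodesic and move along $g_s$, so we can shorten the neck path at the same time. We end with an $\mathrm O(n)$-invariant Ricci positive metric on $S^n$. It is conformal to a round metric, and $(*)$ applies again.

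## 3. The components

From now on $n\ge29$ and $a=n-24\ge5$. Let $C=S^1$, and let $L_d$ denote $\mathbb H$ with $z\in C$ acting by left multiplication by $z^d$. Put
$$U_+=\mathbb R^a\oplus L_{105}\oplus L_7\oplus L_3^2,\qquad U_-=\mathbb R^a\oplus L_{105}\oplus L_7\oplus L_5^2,$$
with $C$ acting trivially on $\mathbb R^a$.

For the hemisphere $N_{\phi_+}$, let $C$ act on $\mathbb R^m\times\mathbb H^2$ as $U_+\oplus L_5^2$. For $N_{\phi_-}$, let it act as $U_-\oplus L_3^2$. Both actions factor through $\mathcal G$. Fix $A\in\mathrm{SO}(n)$ to be the interchange of the last two blocks $\mathbb R^8$. It intertwines the two actions. Thus $C$-equivariant families of knots $\phi_\pm$ give $C$-equivariant families of Riemannian manifolds $X(\phi_+,\phi_-,A)$.

We use the Kreck–Stolz invariant ([KS, Propositions 2.13 and 2.14]; see also [W, Lemma 2.1]). On a homotopy $(4k-1)$-sphere, $|s(g)|$ is constant on path components of the moduli space of positive scalar curvature (psc) metrics. If $g$ extends to a psc metric on a parallelisable manifold $W$, as a product near the boundary, then
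$$|s(g)|=\frac{|\operatorname{sign}W|}{2^{2k+1}(2^{2k-1}-1)}.\tag{3}$$
The next lemma supplies such extensions. It is a relative version of the Lawson–Yau argument [LY], using Cheeger's deformation.

**Lemma 5.** *Let $W^{n+1}$ be a compact connected manifold with a nontrivial semifree $\mathrm{Sp}(1)$-action that admits a metric with round orbits. Let $g$ be a psc metric with round orbits on $\partial W$. Then $g$ is isotopic through psc metrics to a metric that extends to a psc metric on $W$, as a product near the boundary.*

*Proof.* On the free part, a metric with round orbits has the form $g=\bar g+f^2|\theta|^2$ for a connection $\theta$. With $u=\log f$,
$$\mathrm{scal}=\overline{\mathrm{scal}}+6f^{-2}-f^2\Omega-6\bar\Delta u-12|du|^2,$$
where $\Omega\ge0$ does not depend on $f$.

For $t\ge0$ put $h=1+tf^2$, $\alpha=1/h$ and $g_t=\bar g+\alpha f^2|\theta|^2$. This metric is smooth everywhere, since $g_t=g-t\alpha\sum_i g(\xi_i^*,\cdot)^2$ for an orthonormal basis $\xi_i$ of $\operatorname{Im}\mathbb H$. The deformation replaces $du$ by $\alpha\,du$, and $d\alpha=-2\alpha(1-\alpha)du$. Substitution gives
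$$\mathrm{scal}_t=\alpha\,\mathrm{scal}_0+(1-\alpha)\big(\overline{\mathrm{scal}}+6f^{-2}\big)+6t+24\alpha(1-\alpha)|du|^2,\tag{4}$$
$$\mathrm{scal}_t-3\frac{\Delta_{g_t}h}{h}=\mathrm{scal}_0+6t+(1-\alpha)f^2\Omega+6\alpha(1-\alpha)|du|^2.\tag{5}$$

Use an invariant partition of unity to extend $g$ over $W$, with round orbits and as a product near the boundary. By O'Neill's formula, $\overline{\mathrm{scal}}$ is bounded below. The free part is dense, so (4) shows that $g_T$ is psc on $W$ for large $T$. It is still a product near the boundary.

On $\partial W$, the scalar curvature of $h^{3/(n-1)}g_t$ has the sign of
$$\mathrm{scal}_t-3\frac{\Delta_{g_t}h}h+3(1-\lambda)|d\log h|^2,\qquad\lambda=\frac{3(n-2)}{4(n-1)}<1 .$$
By (5), these metrics form a psc path starting at $g$. At $t=T$ we reach a psc metric conformal to the psc metric $g_T|_{\partial W}$. Conformal psc metrics are isotopic, by linearity of the conformal Laplacian. ∎

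**Proposition 6.** *Let $\Sigma^n$ be a homotopy sphere bounding a parallelisable manifold. There is a knot $\phi$, equivariant for the action $U_+\oplus L_5^2$, such that $M_\phi\cong\Sigma$ and the fixed sets $K^C$ and $K^{\mathbb Z/7}$ are simply connected. For the standard sphere one can take $\phi=x$. If $n\equiv3\pmod4$, such knots give infinitely many components $\mathcal C(\phi)$.*

*Proof.* The claim about $x$ is clear. It settles even $n$, where $\Sigma$ is standard [KM].

For odd $n$ write $m=2e-1$, so $e\ge11$. Put
$$p(z)=\begin{cases}z_0^3+z_1^{6l-1}+z_2^2+\dots+z_e^2,& n\equiv3\pmod 4,\ l\ge1,\\ z_0^3+z_1^2+\dots+z_e^2,& n\equiv1\pmod 4.\end{cases}$$
Consider the $n$-dimensional link of $p(z)+\zeta_1^2+\dots+\zeta_4^2$. We use Brieskorn's results [Bri]. In the second case the link is the Kervaire sphere, the only possible nonstandard $\Sigma$ in these dimensions. In the first case its Milnor fibre $W_l$ is parallelisable of signature $\pm8l$, and each $\Sigma$ occurs as the link for infinitely many $l$.

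Identify $\mathbb H^2=\mathbb R^4\oplus\mathbb R^4$ with $\mathbb C^4$ by $\zeta=v_1+\sqrt{-1}\,v_2$. Then
$$\mu=\Big(\sum\zeta_j^2,\ \mu'\Big)\in\mathbb C\oplus\operatorname{Im}\mathbb H,$$
and $C$ acts trivially on the summand $\mathbb C$. On the unit sphere $B'\subset\mathbb C^{e+1}\oplus\operatorname{Im}\mathbb H$ define $\phi(z,\iota)=(-p(z),\iota)$. Zero is a regular value, $K$ is the link of $p$, and
$$M_\phi=\Big\{p(z)+\sum\zeta_j^2=0,\quad |z|^2+|\mu'(\zeta)|^2=1\Big\}.$$
On the punctured variety, $|z|^2+|\mu'|^2$ increases from $0$ to $\infty$, with positive derivative, along each orbit of the weighted $\mathbb R_+$-action. So $M_\phi$ is $\mathrm{Sp}(1)$-equivariantly diffeomorphic to the link above.

Let $C$ rotate the last eight coordinates $z_j$ in pairs, through $\mathrm{SO}(2)^4$, with speeds $105,7,3,3$. Then $\phi$ is equivariant. The sets $K^C$ and $K^{\mathbb Z/7}$ are Brieskorn links of dimensions $a\ge5$ and $a+8$, hence simply connected.

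At a point of $K^C$, the tangent representation of $K$ is $U_+$. By the equivariant submersion and disc theorems, there is an equivariant diffeomorphism $B\cong B'$ under which $\phi=x$ near the pole $y_0=-1$. After a conformal dilation along the $y_0$-axis, $\phi$ is a positive invariant function times $x$ near $\{y_0\le0\}$. Dividing by an invariant positive extension of this function gives a knot. None of this changes the $\mathrm{Sp}(1)$-manifold $M_\phi$.

Finally, let $n\equiv3\pmod4$. The metric induced on $W_l$ from Euclidean space has round orbits. Lemma 5 and (3) show that $|s(X(\phi,x,I))|$ is a fixed nonzero multiple of $l$. So different values of $l$ give different components. ∎

## 4. Rigid circle actions

### 4.1 Homology spheres

**Lemma 7.** *For each $k\ge5$ there is a compact contractible domain $\Delta_k\subset\mathbb R^{k+1}$ whose boundary $P_k$ has the following properties. The group $\Gamma_k=\pi_1P_k$ is torsion-free and centreless. For every $N\ge1$, the fundamental class of $P_k^{\#N}$ is nonzero in $H_k(\Gamma_k^{*N};\mathbb Q)$ and is fixed by every automorphism of the free product $\Gamma_k^{*N}$.*

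*Proof.* Let $P_3$ be a hyperbolic integral homology $3$-sphere with trivial isometry group. One can take $1/d$-surgery, for large $d$, on a hyperbolic knot without symmetries (see [HW, Ko]). Put $\Lambda=\Gamma_3=\pi_1P_3$. By Mostow rigidity, all automorphisms of $\Lambda$ are inner. Choose a maximal cyclic subgroup $\langle t\rangle\subset\Lambda$; it is malnormal.

Write $P^\circ$ for $P$ minus an open disc. For $k\ge4$, the homology $k$-sphere $\partial(P_3^\circ\times D^{k-2})$ has fundamental group $\Lambda$. Define $P_k$ by replacing a tube $S^1\times D^{k-1}$ around a loop representing $t$ with $S^1\times P_{k-1}^\circ$. Then $P_k$ is a homology sphere, and
$$\Gamma_k=\Lambda*_{\langle t\rangle}\big(\langle t\rangle\times\Gamma_{k-1}\big).$$
Inductively, this group is torsion-free. It is freely indecomposable, since its two vertex groups are noncyclic, freely indecomposable, and intersect nontrivially. Mayer–Vietoris identifies $H_k(\Gamma_k)$ with $H_k(\langle t\rangle\times\Gamma_{k-1})$, and $[P_k]$ with $[t]\times[P_{k-1}]$. So $[P_k]$ is rationally nonzero.

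By malnormality, no nontrivial element fixes a path of length three in the Bass–Serre tree. Hence the centraliser of a nontrivial element is either cyclic or conjugate to $\langle t\rangle\times Z_{\Gamma_{k-1}}(\gamma)$ for some $\gamma\in\Gamma_{k-1}$. In particular $\Gamma_k$ is centreless. If $\gamma\ne1$, the centre of the latter centraliser contains $\mathbb Z^2$. So, up to conjugacy, $\langle t\rangle\times\Gamma_{k-1}$ is the only nonabelian centraliser with infinite cyclic centre.

After composition with an inner automorphism, any automorphism therefore preserves this subgroup, its centre $\langle t\rangle$, and its commutator subgroup $\Gamma_{k-1}$. It induces an automorphism of $\Gamma_k/\langle\!\langle\Gamma_{k-1}\rangle\!\rangle=\Lambda$. That automorphism is inner, so malnormality forces $t\mapsto t$. By induction, $[P_k]$ is fixed. By Kurosh's theorem, automorphisms of $\Gamma_k^{*N}$ permute the conjugacy classes of the factors. So they fix $[P_k^{\#N}]$.

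Let $k\ge5$. By Kervaire [Ke], after connected sum with a homotopy sphere, $P_k$ bounds a contractible manifold $\Delta_k$. The h-cobordism theorem shows that $\Delta_k\times I$ is a disc. Thus the double of $\Delta_k$ is $S^{k+1}$, and $\Delta_k$ embeds in $\mathbb R^{k+1}$. ∎

### 4.2 Equivariant knots that are nonequivariantly trivial

For a Euclidean space $S$, a *long knot* on $S$ is a smooth map $\psi:S\times\mathbb R^5\to\mathbb R^5$ that has regular value $0$ and equals $x$ outside a compact set. Central projection of $\{y_0>0\}$, with $\psi=\phi/y_0$, identifies knots with long knots on $\mathbb R^m$.

Let $H\subset C$ be a closed subgroup. Let it act on $\mathbb R^5$ by either action from §3. It fixes the first coordinate $x_0$; write $x=(x_0,x')$. Let $S=S^H\oplus S'$ be an orthogonal $H$-representation with $k=\dim S^H\ge5$ and $S'\ne0$.

**Lemma 8.** *There is an $H$-equivariant long knot $\xi$ on $S$ that is nonequivariantly isotopic to $x$ and satisfies $\xi^{-1}(0)^H\cong\mathbb R^k\#P_k$.*

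*Proof.* We use the familiar action on the boundary of a contractible manifold times a disc, which goes back to Montgomery–Samelson. Place $\Delta_k$ in $S^H\times\{x_0>0\}$. In $S\times\mathbb R$, join $\Delta_k\times D(S')$ to the half-space $\{x_0\le0\}$ by an invariant tube along an arc in $S^H\times\mathbb R$. Round the corners invariantly, and call the result $\Omega$. Then $(\partial\Omega)^H\cong\mathbb R^k\#P_k$.

Choose an invariant defining function $\xi_0$ for $\Omega$ that equals $x_0$ outside a compact set. With a radial bump function $\beta(x')$ equal to $1$ near $0$, put
$$\xi=\big(\beta\xi_0+(1-\beta)x_0,\ x'\big).$$
This is an equivariant long knot with zero set $\partial\Omega\times\{0\}$.

By the h-cobordism theorem, $\Delta_k\times D(S')$ is a disc. So a compactly supported ambient isotopy takes $\Omega$ to the half-space. Transport $\xi_0$ along this isotopy, and then interpolate linearly to $x_0$. The displayed formula turns this into an isotopy from $\xi$ to $x$. ∎

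Fix $i\ge1$. Let $V=\mathbb C^{i+1}$ with the scalar action of $C$, and let $S^V=V\cup\{\infty\}$.

**Lemma 9.** *Let $H=\mathbb Z/p$, with $p$ prime. For each $N=p^s$ with $s\ge2i+1$, there is a smooth $H$-equivariant family of long knots $\xi_u$, $u\in S^V$, with $\xi_\infty=x$ and $\xi_{0}^{-1}(0)^H\cong\mathbb R^k\#P_k^{\#N}$.*

*Proof.* Consider the long knots that equal $x$ outside the unit ball. They form an open subset of an affine Fréchet space, on which $H$ acts by conjugation. Let $\mathcal K$ be the component of $x$. After rescaling, the knot $\xi$ of Lemma 8 lies in $\mathcal K^H$.

Shrinking two knots and placing them side by side along a direction in $S^H$ defines an equivariant multiplication on $\mathcal K$, with homotopy unit $x$. So $\mathcal K$ is a simple space. The $p$-th power map $\Pi:\mathcal K\to\mathcal K$ is equivariant, fixes $x$, and induces multiplication by $p$ on all homotopy groups.

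Suppose an equivariant map $EH\to\mathcal K$ equals $x$ on the $(d-1)$-skeleton, where $d\ge1$. The obstruction to deforming it to equal $x$ on the $d$-skeleton lies in $H^d(H;\pi_d\mathcal K)$. This group is killed by $p$, so the obstruction vanishes after composition with $\Pi$.

Start with the constant map $\xi$. It can be deformed to $x$ on the $0$-skeleton, since $\mathcal K$ is connected. By induction, the constant map $\Pi^s(\xi)$ is equivariantly homotopic to $x$ on the $s$-skeleton. The same then holds on the free $H$-complex $S(V)$, which has dimension $2i+1\le s$.

This homotopy is an equivariant map $S^V\to\mathcal K$ with values $\Pi^s(\xi)$ at $0$ and $x$ at $\infty$. Make it constant near both poles, approximate it smoothly, and average over $H$. The knot $\Pi^s(\xi)$ consists of $N$ rescaled translates of $\xi$, so its fixed set is as stated. ∎

### 4.3 The families

Fix $\phi$ as in Proposition 6, and view it as a long knot on $U_+$. Near a point of $\mathbb R^a$ far from its support, insert the knot of Lemma 8 for $H=C$ and $S=U_+$. Call the result $\phi'$. It is $C$-equivariant and isotopic to $\phi$.

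In $X_\infty=X(\phi',x,A)$, the $C$-fixed set is
$$F\cong K^C\#P_a,\qquad\text{so }\pi_1F=\Gamma_a .$$
The $\mathbb Z/7$-fixed set is $K^{\mathbb Z/7}\#\,\partial(\Delta_a\times D^8)$, which is simply connected.

Choose orbits in $U_+$ with isotropy groups exactly $\mathbb Z/3$ and $\mathbb Z/7$, and an orbit in $U_-$ with isotropy group exactly $\mathbb Z/5$. Choose disjoint tubular neighbourhoods $C\times_HS$ of them, far from the support of $\phi'$. The dimension $k=\dim S^H$ is $a+11$ for $p=3,5$, and $a+7$ for $p=7$. In each case $S\ne S^H$.

On each tube $C\times_H(S\times\mathbb R^5)$, replace the trivial knot $[z,s,x]\mapsto zx$ by
$$[z,s,x]\longmapsto z\,\xi_{z^{-1}u}(s,x),\qquad u\in S^V,$$
using a family from Lemma 9 with $N=N_p$. This is well defined by $H$-equivariance. Zero is a regular value because it is so on each slice.

We obtain $C$-equivariant families of knots $\phi_{\pm,u}$ over $S^V$. They give a $C$-equivariant bundle over $S^V$ with an invariant fibrewise Ricci positive metric, and with fibres
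$$X_u=X(\phi_{+,u},\phi_{-,u},A).$$
By (2), every fibre lies in $\mathcal C(\phi)$. So we have a continuous map
$$f:S^V/C\longrightarrow\mathcal C(\phi),\qquad [u]\mapsto[X_u].\tag{6}$$

**Proposition 10.** *The action of $C$ on $X_0\cong\Sigma$ is rigid. Its fixed set $F$ is an integral homology $a$-sphere, and $\pi_1(X_0^{\mathbb Z/7})\cong\Gamma_{a+7}^{*N_7}$.*

*Proof.* The tubes contain no $C$-fixed points, so the fixed set is still $F$. It is a homology sphere by Smith theory. The tangent representation at a point $o\in F$ is
$$\mathbb R^a\oplus L_{105}\oplus L_7\oplus L_3^2\oplus L_5^2.\tag{7}$$
In particular the action is effective.

*Step 1: the fixed sets of the cyclic groups.* Let $p\in\{3,5,7\}$, $H=\mathbb Z/p$ and $Y=X_0^H$. By Smith theory $Y$ is a mod $p$ homology sphere, so it is connected and orientable. Its dimension is $k+1$.

Only the tube belonging to $p$ contains $H$-fixed points. In the hemisphere containing that tube, $H$ fixes no nonzero vector of $\mathbb H^2$. So $Y$ is obtained from $X_\infty^H$ by replacing $C/H\times D^k$ with $C/H\times(P_k^{\#N_p})^\circ$.

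The orbit space $Y/C$ is a $k$-dimensional polyhedron. Its principal part is a connected orientable manifold, whose complement has codimension at least two. Indeed, fixed sets of subgroups of $C$ have even codimension in $Y$, and $F$ has codimension at least eight. So $Y/C$ has a fundamental class.

Collapsing the complement of the inserted piece gives a degree-one map $Y/C\to P_k^{\#N_p}$. Put $\Gamma=\Gamma_k^{*N_p}$. The induced homomorphism $\pi_1Y\to\Gamma$ is onto. By Lemma 7,
$$\text{the fundamental class of $Y/C$ has nonzero image in } H_k(\Gamma;\mathbb Q).\tag{8}$$
For $p=7$, the manifold $X_\infty^H$ is simply connected. Van Kampen's theorem then shows that $\pi_1Y\to\Gamma$ is an isomorphism. Hence so is $\pi_1(Y/C)\to\Gamma$.

*Step 2: there is no larger torus.* Let a torus $T\supset C$ act smoothly and effectively on $X_0$. It preserves each $Y$. We claim that its orbits in $Y$ have dimension at most one. The argument is of the type introduced by Conner–Raymond.

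The image of $\pi_1T$ in $\pi_1Y$ is central, so it maps trivially to the centreless group $\Gamma$. The $T$-action therefore lifts to the $\Gamma$-cover $\hat Y$ and commutes with the deck group [Bre, I.9]. Since $T$ is compact, $\Gamma$ acts properly on $\hat Y/T$. Since $\Gamma$ is torsion-free, it acts freely.

Thus $\hat Y/T\to Y/T$ is a $\Gamma$-cover, and its pullback to $Y/C$ is $\hat Y/C$. So the classifying map $Y/C\to B\Gamma$ factors through $Y/T$ up to homotopy. By (8), $\dim Y/T\ge k$. This proves the claim.

Let $T_p$ be the identity component of the kernel of the $T$-action on $Y$. It has codimension one, and $T=C\cdot T_p$. Hence $T$ fixes $o$ and preserves each weight space in (7).

The group $T_p$ acts trivially on $L_{105}\subset T_oY$, and $C$ does not. So $T_p$ is the identity component of the kernel of $T$ on $L_{105}$. In particular $T_3=T_5=T_7$. The three tangent spaces $T_oY$ span (7), so this group acts trivially on $T_oX_0$. It is therefore trivial, and $T=C$.

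*Step 3: there is no larger connected group.* By Step 2, a larger compact connected group $G$ would be $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$, with maximal torus $C$. Either $G$ fixes $o$, and $T_oX_0$ is a nontrivial $G$-representation, or $T_oX_0$ contains $\mathfrak g/\mathfrak c$. In both cases $C$ has a weight $1$ or $2$ at $o$. This contradicts (7).

*Step 4: there is no inversion.* Suppose a diffeomorphism conjugates each $z\in C$ to $z^{-1}$. It preserves $F$ and $Y=X_0^{\mathbb Z/7}$. It preserves the orientation of $F$, by Lemma 7 applied to $\pi_1F=\Gamma_a$.

The normal bundle of $F$ in $Y$ has a complex structure in which all weights are positive, and its complex rank is four. The diffeomorphism acts antilinearly on it, and so preserves its orientation. Hence it preserves the orientation of $Y$. Since it reverses the orbits, it reverses the orientation of $Y/C$.

It thus induces an automorphism of $\pi_1(Y/C)=\Gamma$ that negates the class in (8). This contradicts Lemma 7. ∎

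## 5. Cohomology classes on the moduli space

Cohomology in this section is singular, with rational coefficients. Let $D=\mathrm{Diff}(\Sigma)$, let $\mathcal R$ be the space of all metrics on $\Sigma$, and put
$$\mathcal M=\mathcal R/D,\qquad \mathcal B=ED\times_D\mathcal R .$$
For $Z\subset\mathcal M$, write $\mathcal B_Z$ for its preimage in $\mathcal B$. Let $\mathcal S\subset\mathcal M$ consist of the metrics with positive-dimensional isometry group.

We use Ebin's slice theorem [E] (see also [CK]) in the following form. Let $g\in\mathcal R$ and $G=\mathrm{Isom}(g)$. The orbit of $g$ has arbitrarily small invariant open neighbourhoods $D\times_GO$, where $O$ is $G$-homeomorphic to a convex invariant neighbourhood of zero in a linear Fréchet $G$-space. Moreover, $D\to D/G$ has local sections.

**Lemma 11.** *The map $H^*(\mathcal M,\mathcal S)\to H^*(\mathcal B,\mathcal B_{\mathcal S})$ is an isomorphism.*

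*Proof.* The sets $O/G$ form a basis of the topology of $\mathcal M$. Any space over $\mathcal M$ is weakly equivalent to the homotopy colimit of its parts over the members of a basis [Lu, Theorem A.3.1]. So it suffices to prove the assertion over each $O/G$.

Let $O'\subset O$ be the set of points with infinite stabiliser. We must compare $H^*(O/G,O'/G)$ with $H^*_G(O,O')$. If $\dim G>0$, both $O$ and $O'$ contract equivariantly to $0$, and both groups vanish. If $G$ is finite, then $O'$ is empty, and both groups are $\mathbb Q$ in degree zero. ∎

Let $C_\alpha\subset D$ be a circle given by Proposition 10. Let $Z_\alpha\subset\mathcal S$ consist of the metrics whose isometry group has identity component conjugate to $C_\alpha$.

The set $Z_\alpha$ is open and closed in $\mathcal S$. Indeed, the isometry group of any metric near $g$ is conjugate to a subgroup of $\mathrm{Isom}(g)$. This gives openness at once. It also shows that a limit of points of $Z_\alpha$ is invariant under a conjugate of $C_\alpha$. Such a limit lies in $Z_\alpha$ by maximality of $C_\alpha$.

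Over $\mathcal B_{Z_\alpha}$, the identity components of the fibrewise isometry groups reduce the structure group of the universal $\Sigma$-bundle to the normaliser of $C_\alpha$. This reduction is locally trivial by the slice theorem. Since there is no inversion, the normaliser equals the centraliser. So $C$ acts fibrewise on this bundle.

The fixed sets form a bundle $\mathcal F\to\mathcal B_{Z_\alpha}$ with fibre $F$. Their fibrewise normal bundle $\nu$ has a complex structure with positive weights. Since $F$ is connected and $H^1(F)=H^2(F)=0$, we have $H^2(\mathcal F)=H^2(\mathcal B_{Z_\alpha})$. So we may regard $c_1(\nu)$ as a class
$$c_\alpha\in H^2(\mathcal B_{Z_\alpha}).$$
Extend it by zero to $\mathcal B_{\mathcal S}$. Define $\omega_\alpha\in H^{2i+1}(\mathcal M)$ as the image of $c_\alpha^i$ under
$$H^{2i}(\mathcal B_{\mathcal S})\xrightarrow{\ \delta\ }H^{2i+1}(\mathcal B,\mathcal B_{\mathcal S})\cong H^{2i+1}(\mathcal M,\mathcal S)\longrightarrow H^{2i+1}(\mathcal M).$$

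### Proof of the Theorem

Fix $\phi$ as in Proposition 6, and let $j=2i+1\ge3$. Carry out the construction of §4.3 for infinitely many different values of $N_7$. This gives rigid circles $C_\alpha$ and maps
$$f_\alpha:S^V/C\to\mathcal C(\phi)$$
as in (6).

By Proposition 10 and Grushko's theorem, the fundamental groups of the $\mathbb Z/7$-fixed sets are pairwise nonisomorphic. So the circles $C_\alpha$ are pairwise nonconjugate. None is conjugate to the circle acting on $X_\infty$, whose $\mathbb Z/7$-fixed set is simply connected. Therefore $f_\beta(0)\in Z_\alpha$ exactly when $\alpha=\beta$, and $f_\beta(\infty)$ lies in no $Z_\alpha$.

Put $P=\{0,\infty\}\subset S^V$. Then $f_\beta$ is a map of pairs $(S^V/C,P)\to(\mathcal M,\mathcal S)$. The Borel construction on our equivariant family is a $\Sigma$-bundle with a fibrewise metric. Its classifying map covers $f_\beta$ and is a map of pairs
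$$(EC\times_CS^V,\ BC\times P)\longrightarrow(\mathcal B,\mathcal B_{\mathcal S}).$$

Let $u$ generate $H^2(BC)$. The class $c_\alpha$ pulls back to zero on $BC\times\{\infty\}$. On $BC\times\{0\}$ it pulls back to zero if $\alpha\ne\beta$. If $\alpha=\beta$, it pulls back to $\pm du$, where $d>0$ is the sum of the positive weights in (7).

The action on $S^V\setminus P$ is free, with quotient $\mathbb{CP}^i\times\mathbb R$. Hence
$$H_C^{2i+1}(S^V,P)\cong H^{2i+1}(S^V/C,P)\cong H^{2i+1}(S^V/C)\cong H^{2i}(\mathbb{CP}^i).$$
Under these identifications, the coboundary from $H^{2i}(BC)\oplus H^{2i}(BC)$ is the difference of the two restrictions to $\mathbb{CP}^i$. By naturality,
$$\big\langle\omega_\alpha,\ (f_\beta)_*[S^V/C]\big\rangle=\begin{cases}\pm d^{\,i},&\alpha=\beta,\\0,&\alpha\ne\beta.\end{cases}$$
The classes $(f_\beta)_*[S^V/C]$ are therefore linearly independent in $H_j(\mathcal M;\mathbb Q)$.

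The space $S^V/C$ is the suspension of $\mathbb{CP}^i$. The rational Hurewicz map of a simply connected suspension is onto in positive degrees. So all these classes come from $\pi_j(\mathcal C(\phi))\otimes\mathbb Q$.

The component $\mathcal C(\phi)$ does not depend on $j$, so it has the required property for every odd $j\ge3$. For $\phi=x$ it is the component of the round metric. For $n\equiv3\pmod4$, Proposition 6 provides infinitely many such components. ∎
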